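\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\ran}{ran}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Non-uniqueness of Leray Solutions of the Complex Ginzburg--Landau Equation with Smooth, Compactly Supported Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for all sufficiently small dissipation, the three-dimensional cubic complex Ginzburg--Landau equation has smooth, compactly supported initial data with a continuum of suitable Leray solutions. The solutions agree until they blow up, satisfy the energy equality across the singularity, and separate immediately afterwards. Radial symmetry can be lost at the singularity, and the smooth data with non-unique evolution are dense in \(L^2\). Dahne and Šverák recently obtained non-uniqueness after blowup for data of infinite energy, by a computer-assisted proof near one value of the dissipation. We obtain compactly supported data for their parameters as well. For small dissipation our proof uses no computer assistance.
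\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the cubic complex Ginzburg--Landau (CGL) equation
\begin{equation}\label{eq:CGL}
 i\partial_t u+(1-i\epsilon)\Delta u+(1+i\delta)|u|^2u=0\quad\text{in }\RR^3\times(t_0,\infty),\qquad u(t_0)=u_0,
\end{equation}
where \(\epsilon>0\) and \(\delta\ge0\). By a \emph{suitable Leray solution} we mean a distributional solution that is weakly continuous from \([t_0,\infty)\) to \(L^2\) and satisfies
\begin{gather}
 \|u(t)\|_2^2+2\int_{t_0}^t\!\int_{\RR^3}\left(\epsilon|\nabla u|^2+\delta|u|^4\right)\le\|u_0\|_2^2\quad\text{for all }t\ge t_0,\label{eq:global}\\
 \partial_t|u|^2+2\epsilon|\nabla u|^2+2\delta|u|^4\le2\operatorname{div}\real\left((\epsilon+i)\bar u\nabla u\right)\quad\text{in }\mathcal D'.\label{eq:local}
\end{gather}
Leray's compactness method gives such a solution for each \(u_0\in L^2\), see~\cite{DGL,GV}. Self-similar singularities were computed by Plecháč and Šverák~\cite{PS} and constructed rigorously by Dahne and Figueras~\cite{DF}.

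Dahne and Šverák~\cite[Theorem~2.7]{DS} showed that one of these singularities has two different continuations when \(\delta=0\) and \(|\epsilon-0.1681|\le10^{-15}\). Their initial datum is the self-similar profile itself, which is not in \(L^2\). They name non-uniqueness for \(u_0\in C_c^\infty\) as the goal of their program. We prove this for their parameters, and also for all small \(\epsilon\) and \(\delta\).

\begin{theorem}[Informal version of Theorem~\ref{thm:main}]\label{thm:informal}
There is \(\epsilon_0>0\) with the following property. Suppose that
\begin{itemize}
\item[(A)] \(0<\epsilon<\epsilon_0\) and \(0\le\delta<\epsilon_0\), or
\item[(B)] \(\delta=0\) and \(|\epsilon-0.1681|\le10^{-15}\).
\end{itemize}
Then some radial \(u_0\in C_c^\infty(\RR^3)\) has a continuum of suitable Leray solutions. They coincide until an isolated singularity forms, and differ right after it. In case (A), a continuum of them cease to be radial at that time. The data in \(C_c^\infty\) with a continuum of suitable Leray solutions are dense in \(L^2\).
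\end{theorem}

Case (B) uses the computer-assisted theorems of~\cite{DS}. Case (A) is independent of them and of all other computations.

Equation~\eqref{eq:CGL} has the scaling and the energy structure of the Navier--Stokes equation. For the latter, Jia and Šverák~\cite{JS} proposed to derive non-uniqueness from an unstable forward self-similar solution. This was done with a singular force in~\cite{ABC} and with singular initial data in~\cite{HWY}; see~\cite{HQSZ} for another construction. Continuation through self-similar singularities has also been studied for geometric flows~\cite{Ilm,BB}. With smooth data, the singular state from which the solutions branch cannot be chosen freely, since the equation has to produce it. This is the main difficulty in case (A).

\subsection{Self-similar solutions and unstable pairs}

Write~\eqref{eq:CGL} as \(\partial_tu=Au+F(u)\), with \(A=(\epsilon+i)\Delta\) and \(F(u)=(i-\delta)|u|^2u\). Let \(\Lambda=\sqrt{2|t|}\) and \(\omega\in\RR\). The function
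\begin{equation}\label{eq:U}
 U(x,t)=\Lambda^{-1-i\omega}Q_\pm(x/\Lambda),\qquad\pm t>0,
\end{equation}
is a solution for \(t\ne0\) if
\begin{equation}\label{eq:Q}
 AQ_\pm\pm(1+i\omega+\xi\cdot\nabla)Q_\pm+F(Q_\pm)=0.
\end{equation}
A smooth radial solution of~\eqref{eq:Q} with \(|\xi|^{1+i\omega}Q_\pm(\xi)\to p\ne0\) at infinity is a \emph{forward} (\(+\)) or \emph{backward} (\(-\)) \emph{profile}, with frequency \(\omega\) and amplitude \(p\). If the two amplitudes agree, then \(U\) has the limit \(U(x,0)=p|x|^{-1-i\omega}\) from both sides. The linearizations
\[
 L_\pm=A\pm(1+i\omega+\xi\cdot\nabla)+K_\pm,\qquad K_\pm\phi=(i-\delta)\left(2|Q_\pm|^2\phi+Q_\pm^2\bar\phi\right),
\]
are real-linear, and their spectra always refer to the complexification.

\begin{definition}
An \emph{unstable pair} consists of profiles \(Q_-\) and \(Q_+\) with the same frequency and amplitude, such that \(L_+\) has an eigenvalue with positive real part on \(L^2(\RR^3)\).
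\end{definition}

In this language, \cite[Theorems~4.1--4.3]{DS} state that an unstable pair exists in case (B). Our \(\omega\) is their \(\omega/\kappa\), and \(L_+\) is conjugate to their \(2L_{\hat Q}\) by a scaling and a phase rotation.

\subsection{Range of the parameters and stability}

Some upper bound on \(\epsilon\) is necessary. The \(L^q\) norm of a smooth solution is non-increasing when \(q-2\le2\epsilon\sqrt{q-1}\), cf.~\cite{DGL}, and this excludes blowup for \(\epsilon>1/\sqrt8\). Our \(\epsilon_0\) is not explicit, and we do not treat the values of \(\epsilon\) between cases (A) and (B).

We show that the non-uniqueness persists under a set of perturbations of finite codimension, without any symmetry. We do not prove that it holds for an open set of data. The only obstacle is the stability of the blowup itself: by the results of Section~\ref{sec:pde}, every solution with data in \(C_c^\infty\) that converges to \(Q_-\) at a power rate has a continuum of continuations.

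\subsection{Proof strategy and organization of the paper}

Section~\ref{sec:pde} deduces the theorem from the existence of an unstable pair. We place compactly supported data on the stable manifold of \(Q_-\) by a finite-dimensional correction, as is done for Schrödinger equations in~\cite{Li,BCGS}. At the blowup time, the solution differs from \(U(\cdot,0)\) by a subcritical remainder. We then follow~\cite{JS} in the form given by Hou, Wang and Yang~\cite{HWY}, where the remainder and the unstable directions are treated in a single fixed-point argument.

The remaining sections construct an unstable pair in case (A), by perturbation from the Schrödinger equation \(\epsilon=\delta=0\). Section~\ref{sec:ode} sets up a shooting problem in the spirit of~\cite{PS}, and Section~\ref{sec:pair} carries out the construction. The idea is that a forward profile of large amplitude is close, after rescaling, to the radial solution of
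\begin{equation}\label{eq:LE}
 \Delta W+W^3=0,\qquad W(0)=1.
\end{equation}
Section~\ref{sec:LE} shows that \(W\) is unstable under non-radial perturbations.

We therefore need backward Schrödinger profiles of arbitrarily large amplitude. The computer-assisted results~\cite{DoS,DF} do not provide these, so we construct them in Section~\ref{sec:large}. For large \(\omega\) the profile equation has the quasi-classical limit studied by Zakharov and Kuznetsov~\cite{ZK}. The obstruction to an exact solution is exponentially small in \(\omega\). We show that it changes sign infinitely often, without computing it, by means of Landau's theorem on Laplace transforms.

\section{Non-uniqueness from an unstable pair}\label{sec:pde}

Fix \(\epsilon>0\), \(\delta\ge0\) and an unstable pair. The kernel \(\Gamma\) of \(e^{tA}\) is radial and satisfies \(|\Gamma|\le Ct^{-3/2}e^{-c|x|^2/t}\). Solutions are understood in the mild sense. Bounded solutions are smooth and unique forward in time, and they stay in \(L^2\) if they start there.

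For \(\pm t>0\), put \(s=\pm\log\Lambda\) and \(u=\Lambda^{-1-i\omega}(Q_\pm+\phi)(x/\Lambda,s)\). Then
\[
 \partial_s\phi=L_\pm\phi+N_\pm(\phi),\qquad N_\pm(\phi)=F(Q_\pm+\phi)-F(Q_\pm)-K_\pm\phi.
\]
The interval \(-\frac12\le t<0\) corresponds to \(s\ge0\), and \(0<t\le\frac12\) corresponds to \(s\le0\). We work in \(X_-=C_0(\RR^3)\) and \(X_+=L^2\cap C_0(\RR^3)\).

\begin{lemma}\label{lem:split}
For all but countably many \(\beta>-\frac12\) there are \(\eta>0\) and a finite-rank projection \(\Pi\) on \(X_\pm\), commuting with \(e^{sL_\pm}\) and with rotations, such that
\[
 \|e^{sL_\pm}(1-\Pi)\|\le Ce^{(\beta-\eta)s},\qquad\|e^{-sL_\pm}\Pi\|\le Ce^{-(\beta+\eta)s},\qquad s\ge0.
\]
For \(L_+\), the complexified range of \(\Pi\) contains every \(L^2\) eigenfunction whose eigenvalue has real part greater than \(\beta\).
\end{lemma}

\begin{proof}
The operator \(L_\pm-K_\pm\) generates the strongly continuous semigroup
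\begin{equation}\label{eq:S}
 S_\pm(s)\phi=e^{\pm(1+i\omega)s}(e^{\tau A}\phi)(e^{\pm s}\,\cdot),\qquad\tau=\tfrac12|e^{\pm2s}-1|.
\end{equation}
Its norm on \(X_\pm\) is at most \(Ce^{-s/2}\). For \(S_+\) this uses \(\|e^{\tau A}\|_{L^2\to L^\infty}\le C\tau^{-3/4}\). For \(s>0\), \(S_\pm(s)\) maps \(X_\pm\) boundedly into \(C_b^1\), and the coefficients of \(K_\pm\) are \(O(\langle\xi\rangle^{-2})\). So \(K_\pm S_\pm(s)\) is compact by the Arzelà--Ascoli theorem. Hence
\[
 e^{L_\pm}-S_\pm(1)=\int_0^1e^{(1-s)L_\pm}K_\pm S_\pm(s)\,ds
\]
is compact, being a strong integral of compact operators~\cite[Appendix~C]{EN}. The essential spectral radius of \(e^{L_\pm}\) is thus at most \(e^{-1/2}\). Take \(\beta\) such that the circle of radius \(e^\beta\) avoids the spectrum, and let \(\Pi\) be the Riesz projection for its exterior. Finally, Duhamel's formula and the \(L^2\to L^\infty\) bound show that \(e^{L_+}\) maps \(L^2\) into \(X_+\). So the \(L^2\) eigenfunctions belong to the complexification of \(X_+\).
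\end{proof}

\begin{proposition}\label{prop:blowup}
There are \(\theta\in(0,\frac12)\), a finite-dimensional real subspace \(\mathcal V\subset C_c^\infty\), and a Lipschitz map \(\Theta\) from a neighborhood of zero in \(C_0\) to \(\mathcal V\), with \(\Theta(0)=0\), such that the solution with \(u(-\frac12)=Q_-+g+\Theta(g)\) exists for \(t<0\) and satisfies
\begin{equation}\label{eq:rate}
 \|u(t)-U(t)\|_\infty\le C|t|^{(\theta-1)/2}.
\end{equation}
If \(g\) is radial, so is \(\Theta(g)\).
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:split} to \(L_-\) with \(\beta=-\theta\). Take a basis of \(\ran\Pi\) that extends a basis of its radial part, and approximate it by functions in \(C_c^\infty\), using radial functions for the radial elements. Their span \(\mathcal V\) is mapped bijectively onto \(\ran\Pi\) by \(\Pi\), and the inverse preserves radial symmetry.

Given \(g\) and \(\phi\), define \(\Theta\in\mathcal V\) by \(\Pi(g+\Theta)=-\int_0^\infty e^{-s'L_-}\Pi N_-(\phi(s'))\,ds'\). Map \(\phi\) to
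\[
 e^{sL_-}(1-\Pi)(g+\Theta)+\int_0^se^{(s-s')L_-}(1-\Pi)N_-(\phi(s'))\,ds'-\int_s^\infty e^{(s-s')L_-}\Pi N_-(\phi(s'))\,ds'.
\]
Since \(N_-\) vanishes to second order, for small \(g\) this is a contraction of a small ball in the norm \(\sup_{s\ge0}e^{\theta s}\|\phi(s)\|_\infty\). It is Lipschitz in \(g\), and it preserves radial functions when \(g\) is radial. The fixed point is a solution with \(\phi(0)=g+\Theta\), and its decay is~\eqref{eq:rate}.
\end{proof}

In the next three statements, \(u\) is any solution on \([-\frac12,0)\) with data in \(C_c^\infty\) that satisfies~\eqref{eq:rate} for some \(\theta\in(0,\frac12)\). Define \(q\in(3,4)\) by \(3/q=1-\theta/2\).

\begin{lemma}\label{lem:trace}
The difference \(w=u-U\) has a limit \(w_0\) in \(L^q\) as \(t\uparrow0\). Moreover, \(\|u(t)\|_6\le C|t|^{-1/4}\).
\end{lemma}

\begin{proof}
We have \(w\in C([-\frac12,0);L^q)\) and \(\|U(t)^2\|_q\le C|t|^{-1/2-\theta/4}\). Since \(|F(u)-F(U)|\le C(|U|^2+|w|^2)|w|\), we get from~\eqref{eq:rate} that
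\[
 \|F(u)-F(U)\|_q\le C|t|^{\theta/4-1}+C|t|^{\theta-1}\|w\|_q.
\]
Duhamel's formula and Grönwall's inequality show that \(w\) is bounded in \(L^q\). The right-hand side is then integrable, so the limit exists. The \(L^6\) bound holds for \(U\) by scaling, and for \(w\) by interpolation between \(L^q\) and \(L^\infty\).
\end{proof}

Fix an unstable eigenvalue \(\lambda\) of \(L_+\). From now on, \(\Pi\) is the projection of Lemma~\ref{lem:split} for \(L_+\), with \(0<\beta<\min(\theta/2,\real\lambda)\). Note that \(\Pi\ne0\).

\begin{proposition}\label{prop:continue}
There are \(T>0\) and solutions \(u^\sigma\) on \((0,T]\), indexed by \(\sigma\) in a ball about zero in \(\ran\Pi\), such that \(u^\sigma(t)\to U(0)+w_0\) in \(L^2+L^q\) as \(t\downarrow0\), and
\[
 \|u^\sigma(t)-U(t)\|_\infty\le Ct^{(\beta-1)/2},\qquad\|u^\sigma(t)\|_6\le Ct^{-1/4}.
\]
For each \(t\in(0,T]\), the map \(\sigma\mapsto u^\sigma(t)\) is injective. If \(w_0\) is radial, then \(u^\sigma(t)\) is radial if and only if \(\sigma\) is.
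\end{proposition}

\begin{proof}
Let \(H(\xi,s)=\Lambda^{1+i\omega}(e^{tA}w_0)(\Lambda\xi)\). The heat kernel bounds give \(\|H(s)\|_r\le Ce^{\theta s/2}\) for \(q\le r\le\infty\). The function \(\Lambda^{-1-i\omega}(Q_++H+\phi)(x/\Lambda,s)\) is a solution if
\[
 \partial_s\phi=L_+\phi+M(s,\phi),\qquad M(s,\phi)=F(Q_++H+\phi)-F(Q_+)-K_+\phi.
\]
We have \(|M(s,0)|\le C(|Q_+|^2|H|+|H|^3)\), so \(\|M(s,0)\|_{X_+}\le Ce^{\theta s/2}\) for \(s\le0\). On the ball of radius \(e^{\beta s}\) in \(X_+\), the Lipschitz constant of \(M(s,\cdot)\) is at most \(Ce^{\beta s}\). For \(s\le s_0\) consider
\[
 \phi(s)=e^{(s-s_0)L_+}\sigma+\int_{-\infty}^se^{(s-s')L_+}(1-\Pi)M(s',\phi)\,ds'-\int_s^{s_0}e^{(s-s')L_+}\Pi M(s',\phi)\,ds'.
\]
Use the norm \(\sup_{s\le s_0}e^{-\beta s}\|\phi(s)\|_{X_+}\). On its unit ball the integral terms are bounded by \(C(e^{(\theta/2-\beta)s_0}+e^{\beta s_0})\) and have Lipschitz constant \(Ce^{\beta s_0}\). Choose first \(-s_0\) large and then \(\sigma\) small. There is then a unique fixed point in the unit ball, and it satisfies \(\Pi\phi(s_0)=\sigma\).

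Put \(T=e^{2s_0}/2\). The two bounds follow by scaling. As \(t\downarrow0\), the contribution of \(\phi\) tends to zero in \(L^2\), \(e^{tA}w_0\to w_0\) in \(L^q\), and \(U(t)\to U(0)\) in \(L^2+L^q\) by dominated convergence.

By forward uniqueness, \(u^\sigma(t)\) determines \(u^\sigma(T)\), and hence \(\sigma\). If \(w_0\) is radial, the construction commutes with rotations. Together with injectivity this gives the last claim.
\end{proof}

We set \(u^\sigma=u\) for \(t<0\) and \(u^\sigma(0)=U(0)+w_0\).

\begin{lemma}\label{lem:leray}
On \([-\frac12,T]\) each \(u^\sigma\) solves~\eqref{eq:CGL}, is continuous in \(H^\alpha\) for \(0\le\alpha<\frac12\), and satisfies~\eqref{eq:global} and~\eqref{eq:local} with equality. It is smooth away from \((0,0)\), and
\begin{equation}\label{eq:pointwise}
 |u^\sigma(x,t)|\le C\big(|x|+\sqrt{|t|}\big)^{-1}.
\end{equation}
It extends to a suitable Leray solution on \([-\frac12,\infty)\).
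\end{lemma}

\begin{proof}
We drop the index \(\sigma\). The function \(u\) is continuous at \(t=0\) in \(L^2+L^q\), and \(\|F(u(t))\|_2\le C|t|^{-3/4}\). So Duhamel's formula holds on the whole interval. It gives \(u\in CH^\alpha\), because \(\frac\alpha2+\frac34<1\). Since \(F(u)\in L^1L^2\), the linear energy estimate gives \(u\in L^2H^1\). It also justifies testing the equation with \(\bar u\), and with \(\bar u\) times a cutoff. This yields both equalities.

Let \(d=|x|+\sqrt{|t|}\). Then \(|F(u)|\le Cd^{-3}+m(t)|u|\), where \(m=C\|u-U\|_\infty^2\) is integrable. We have \(|\Gamma|\le Cd^{-3}\), and parabolic scaling gives \(d^{-3}*d^{-3}\le Cd^{-1}\) for the convolution in space-time. Therefore
\[
 |u|\le C|x|^{-1}+\mathcal T|u|,\qquad(\mathcal Tg)(t)=\int_{-1/2}^tm(t')\,|\Gamma(t-t')|*g(t')\,dt'.
\]
Newton's theorem gives \(|\Gamma(t)|*|x|^{-1}\le C|x|^{-1}\). So \(\mathcal T^n\) has norm at most \(C^n/n!\), both on \(L^\infty L^2\) and for the norm \(\sup|x||g|\). Iterating the inequality gives \(|u|\le C/|x|\). As also \(|u|\le C|t|^{-1/2}\), we obtain~\eqref{eq:pointwise}. Smoothness away from \((0,0)\) follows from local parabolic regularity.

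To extend \(u\), solve from time \(T/2\) with \(F\) replaced by the globally Lipschitz function \((i-\delta)\min(|u|^2,n)u\). For large \(n\) these solutions equal \(u\) on \([T/2,T]\). Their energy identities bound them in \(L^\infty L^2\cap L^2\dot H^1\subset L^{10/3}\). By the Aubin--Lions lemma a subsequence converges in \(L^3_{\rm loc}\). The limit is a solution, and it satisfies~\eqref{eq:global} and~\eqref{eq:local} by lower semicontinuity.
\end{proof}

We can now state the main theorem in full. Case (A) relies on Theorem~\ref{thm:pair} below.

\begin{theorem}\label{thm:main}
There is \(\epsilon_0>0\) such that the following holds in cases (A) and (B) of Theorem~\ref{thm:informal}. There are a radial \(u_0\in C_c^\infty(\RR^3)\), a time \(T>0\), and suitable Leray solutions \(u^\sigma\) on \([-\frac12,\infty)\) with \(u^\sigma(-\frac12)=u_0\), indexed by a ball in \(\RR^n\) with \(n\ge1\), such that:
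\begin{enumerate}
\item The solutions coincide for \(t\le0\), blow up at \((0,0)\), and are pairwise distinct at every \(t\in(0,T]\).
\item On \([-\frac12,T]\) they are smooth away from \((0,0)\), continuous in \(H^\alpha\) for \(0\le\alpha<\frac12\), and satisfy~\eqref{eq:pointwise}. Both energy inequalities are equalities there.
\item In case (A), for all \(\sigma\) outside a proper subspace, \(u^\sigma(t)\) is non-radial at every \(t\in(0,T]\). One can take \(n\to\infty\) as \((\epsilon,\delta)\to(0,0)\).
\item There is a finite-dimensional space \(\mathcal V\subset C_c^\infty\) with the following property. For every \(g\in C_c^\infty\) with \(\|g\|_\infty\) small there is \(g'\in\mathcal V\), with \(\|g'\|_\infty\le C\|g\|_\infty\), such that \(u_0+g+g'\) also has a family of solutions with properties 1 and 2.
\end{enumerate}
Moreover, the data in \(C_c^\infty\) with a continuum of suitable Leray solutions are dense in \(H^\alpha\) for \(0\le\alpha<\frac12\).
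\end{theorem}

\begin{proof}
An unstable pair exists by Theorem~\ref{thm:pair} in case (A), and by~\cite{DS} in case (B). Let \(\chi\in C_c^\infty\) be radial and equal to \(1\) near zero. Then \(g_0=(\chi(\cdot/R)-1)Q_-\) is small in \(C_0\) for large \(R\), and
\[
 u_0=Q_-+g_0+\Theta(g_0)
\]
is radial and belongs to \(C_c^\infty\). Properties 1 and 2 follow from the preceding four results. The blowup follows from~\eqref{eq:rate}, since a non-zero radial solution of~\eqref{eq:Q} has \(Q_-(0)\ne0\).

In case (A) the unstable eigenfunction has angular momentum \(\ell\ge1\), and \(\ell\) can be taken arbitrarily large when \(\epsilon\) and \(\delta\) are small. So \(\ran\Pi\) contains non-radial functions and has dimension at least \(2\ell+1\). This gives property 3. For property 4 take \(g'=\Theta(g_0+g)-\Theta(g_0)\).

Finally, let \(g\in C_c^\infty\) be arbitrary. Apply property 4 to \(rg(r\,\cdot)\) with \(r\) small, and rescale. This shows that \(g+r^{-1}(u_0+g')(\cdot/r)\) has a continuum of suitable Leray solutions. The second term is \(O(r^{1/2-\alpha})\) in \(H^\alpha\).
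\end{proof}

\section{The backward and forward profile equations}\label{sec:ode}

From now on \(\xi\) denotes the radial variable, and we allow \(0\le\epsilon,\delta\le1\). With \(v=\xi Q_\pm\), equation~\eqref{eq:Q} reads
\begin{equation}\label{eq:v}
 (\epsilon+i)v''\pm(\xi v'+i\omega v)+(i-\delta)\xi^{-2}|v|^2v=0.
\end{equation}
The \emph{regular solution} has \(v(0)=0\) and \(v'(0)=Q_\pm(0)=\mu>0\). Near zero it is obtained by iteration from \(Q(\xi)=\mu+\int_0^\xi s(1-s/\xi)\Delta Q(s)\,ds\), and it depends continuously on all parameters.

Near infinity we use the variables
\[
 a=\xi^{i\omega}v,\qquad b=a',\qquad z=a-\frac b{\gamma\xi},\qquad\text{where }\gamma=\mp\frac1{\epsilon+i}.
\]
With \(E=e^{\gamma\xi^2/2}\xi^{2i\omega}\), a direct computation turns~\eqref{eq:v} into
\begin{equation}\label{eq:zb}
 z'=\frac{(1-2i\omega)b}{\gamma\xi^2}+\frac G{\gamma\xi^3},\qquad b'=\frac{E'}Eb-\frac G{\xi^2},\qquad G=\Big(i\omega(1+i\omega)+\frac{i-\delta}{\epsilon+i}|a|^2\Big)a.
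\end{equation}
Apart from the term \(E'b/E\), the right-hand sides and their Lipschitz constants are \(O(\xi^{-2})\) for bounded \((z,b)\). So for a bounded solution, \(z\) and \(a\) both equal \(p+O(1/\xi)\) for some \(p\).

\begin{lemma}\label{lem:infinity}
Let \(K>0\) and \(|\omega|\le K\), and let \(R\) be large in terms of \(K\).
\begin{enumerate}
\item In the forward case, a solution with \(|z(R)|+|b(R)|\le K\) satisfies \(|z|+|b|\le K+1\) on \([R,\infty)\).
\item In the backward case, for each \(|z_1|\le K\) there is a solution on \([R,\infty)\) with \(z(R)=z_1\), \(z=z_1+O(1/R)\) and \(b=O(1/\xi)\). Its value \(b(R)=b_R(z_1,\omega,\epsilon,\delta)\) is a continuous function.
\end{enumerate}
\end{lemma}

\begin{proof}
In the forward case \(|E|\) is non-increasing, so \((|z|+|b|)'\le C\xi^{-2}\) as long as the stated bound holds. In the backward case \(|E|\) is non-decreasing. Integrate the first equation from \(R\), and write the second as
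\[
 b(\xi)=\int_\xi^\infty\frac{E(\xi)}{E(s)}\frac{G(s)}{s^2}\,ds.
\]
This defines a contraction on the set \(\sup|z-z_1|\le1\), \(\sup|b|\le1\). The map is continuous in the parameters, by dominated convergence and the uniform bound \(O(1/\xi)\) on the tails.
\end{proof}

For the rest of this section \(\epsilon=\delta=0\). Then \(\gamma=\pm i\), \(|E|=1\), and
\[
 v''\pm(-i\xi v'+\omega v)+\xi^{-2}|v|^2v=0.
\]
Multiplying by \(\bar v'\) and by \(\bar v\) gives two classical identities for the regular solution, cf.~\cite{BCR}:
\begin{gather}
 \cE'=-\frac{|v|^4}{\xi^3},\qquad\text{where }\cE=|v'|^2\pm\omega|v|^2+\frac{|v|^4}{2\xi^2},\quad\cE(0)=\mu^2,\label{eq:energy}\\
 \int_0^\xi|v|^2=\xi|v|^2\mp2\imag(\bar vv').\label{eq:mass}
\end{gather}

\begin{lemma}\label{lem:limits}
For \(\mu>0\) and \(\omega\ge0\) the regular solution is global, and the limits \(p=\lim z\) and \(B=\lim b/E\) at infinity exist.
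\end{lemma}

\begin{proof}
The inequality \(\cE\le\mu^2\) gives \(|v'|\le C(1+|v|)\), and \(|v|\le C\xi\) for \(\xi\ge1\). So the solution is global, and \(|a|+|b|\le C(1+|z|)\) for large \(\xi\). Hence
\[
 z'=\frac{|a|^2}{\gamma\xi^3}z+O\big(\xi^{-2}(1+|z|)\big).
\]
The first coefficient is imaginary, so \(z\) is bounded by Grönwall's inequality. Then \(b\) is bounded too, and \((z,b/E)'=O(\xi^{-2})\).
\end{proof}

In the backward case we treat \(\bar v\) as an independent unknown \(\tilde v\):
\begin{equation}\label{eq:complex}
 v''+i\xi v'-\omega v+\xi^{-2}v^2\tilde v=0,\qquad\tilde v''-i\xi\tilde v'-\omega\tilde v+\xi^{-2}\tilde v^2v=0.
\end{equation}
The solution with \(v(0)=\tilde v(0)=0\) and \(v'(0)=\tilde v'(0)=\mu\) is holomorphic in \((\xi,\mu,\omega)\). Define \(\tilde a,\tilde b,\tilde z\) by replacing \(i\) with \(-i\), which replaces \(E\) with \(1/E\). For \(|\imag\omega|\le\frac14\), the system for \((z,\tilde z,b/E,\tilde bE)\) on the real axis has a right-hand side that is \(O(\xi^{-3/2})\) on bounded sets. So the four limits \(p,\tilde p,B,\tilde B\) extend holomorphically in \((\mu,\omega)\) to a neighborhood of \((0,\infty)\times[0,\infty)\). We write \(B(\mu,\omega)\) for this backward shooting function.

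\begin{lemma}\label{lem:zero}
We have \(B(\mu,0)\ne0\) for all \(\mu>0\).
\end{lemma}

\begin{proof}
Suppose \(B=0\). Then~\eqref{eq:zb} gives \(v'=b=O(1/\xi)\), and next \(v=a=p+O(\xi^{-2})\). Thus \(\cE\to0\), and~\eqref{eq:energy} implies
\[
 |v(\xi)|^4\le2\xi^2\int_\xi^\infty|v(s)|^4s^{-3}\,ds.
\]
The right-hand side is an average of \(|v|^4\) over \((\xi,\infty)\). So \(|v|\) has no global maximum greater than \(|p|\), that is, \(|v|\le|p|\). But~\eqref{eq:mass} gives \(\int_0^\infty(|p|^2-|v|^2)=0\). Hence \(|v|\) is constant, contrary to \(v(0)=0\) and \(v'(0)\ne0\).
\end{proof}

\section{Existence of an unstable pair}\label{sec:pair}

We construct in turn the backward profile, the forward profile and the eigenvalue. We use two propositions, which are proved in Sections~\ref{sec:LE} and~\ref{sec:large}. Let \(\cH_\ell\subset L^2(\RR^3)\) be the closed subspace spanned by radial functions times spherical harmonics of degree \(\ell\).

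\begin{proposition}\label{prop:LE}
The solution \(W\) of~\eqref{eq:LE} tends to zero at infinity. For arbitrarily large \(\ell\), the operator \(L_W\phi=i(\Delta\phi+2W^2\phi+W^2\bar\phi)\) has a positive eigenvalue on \(\cH_\ell\).
\end{proposition}

\begin{proposition}\label{prop:large}
There are zeros \((\mu_*,\omega_*)\in(0,\infty)\times[1,\infty)\) of \(B\), with \(|p(\mu_*,\omega_*)|\) arbitrarily large, such that \(B\) has non-zero winding number along the boundaries of arbitrarily small real rectangles centered at \((\mu_*,\omega_*)\).
\end{proposition}

\begin{theorem}[Backward profile]\label{thm:backward}
Let \((\mu_*,\omega_*)\) be such a zero, let \(p_*=|p(\mu_*,\omega_*)|>0\), and let \(\eta>0\). For all sufficiently small \(\epsilon,\delta\ge0\) there is a backward profile with \(|\omega-\omega_*|<\eta\) and \(p_*/2\le|p|\le2p_*\).
\end{theorem}

\begin{proof}
Take a rectangle as in Proposition~\ref{prop:large} on which \(|\omega-\omega_*|<\eta\) and \(\big||p|-p_*\big|<p_*/4\). For \(\epsilon=\delta=0\), the corresponding regular solutions \((z,b)\) are uniformly bounded on \([1,\infty)\). Fix a large \(R\). For small \(\epsilon\) and \(\delta\), evaluate the regular solution at \(R\) and set
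\[
 M(\mu,\omega,\epsilon,\delta)=b(R)-b_R(z(R),\omega,\epsilon,\delta).
\]
At \(\epsilon=\delta=0\), compare the regular solution with the one from Lemma~\ref{lem:infinity}, for which \(b\to0\). Grönwall's inequality for \((z,b/E)\) gives \(|B-M/E(R)|\le CR^{-1}|M|\le|M|/2\). So \(M\) has the same winding number as \(B\). By continuity, \(M\) has a zero in the rectangle for all small \(\epsilon\) and \(\delta\). At this zero the two solutions coincide, and they form a profile of amplitude \(z(R)+O(1/R)\).
\end{proof}

In the forward case we write \(\nu\) instead of \(\mu\), and \(p_+(\nu)\) instead of \(p\).

\begin{lemma}\label{lem:proper}
Let \(\epsilon=\delta=0\) and fix \(\omega>0\). Then \(|p_+(\nu)|\le\nu/\sqrt\omega\), and \(|p_+(\nu)|\to\infty\) as \(\nu\to\infty\).
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{eq:energy}. For the second we assume \(|p_+|\le K\) and bound \(\nu\). Constants depend only on \(K\) and \(\omega\).

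We first bound the limit \(B\) of the forward solution. Suppose that \(\xi_1=|B|/(K+1)\) is large. Consider a half-line contained in \([\xi_1,\infty)\) on which \(|a|\le2K+2\). There~\eqref{eq:zb} gives \(b=BE+O(1/\xi)\). Integration by parts gives \(\int_\xi^\infty Es^{-2}\,ds=O(\xi^{-3})\), and \(|B|\le(K+1)\xi\), so \(z=p_++O(\xi^{-2})\). Hence \(|a|\le2K+1+O(\xi_1^{-2})\). By continuity these estimates hold on all of \([\xi_1,\infty)\). On the other hand, the left-hand side of~\eqref{eq:mass} is non-negative, which says that
\[
 |b|^2\le\xi^2|z|^2+2\omega|a|^2.
\]
At \(\xi_1\) this reads \((K+1)^2\le K^2+O(\xi_1^{-2})\), a contradiction.

So \(p_+\) and \(B\) are bounded. Integrating~\eqref{eq:zb} from infinity, we bound \(v(R)\) and \(v'(R)\) at a fixed large \(R\). Then~\eqref{eq:mass} bounds \(\int_0^R|v|^2\), and also \(\int_0^R|\imag(\bar vv')|\). The equation gives
\[
 \big(2\xi\cE-\real(\bar vv')\big)'=|v'|^2+3\omega|v|^2+\xi\imag(\bar vv'),
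\]
so \(J=\int_0^R|v'|^2\) is bounded. Finally, \(|v|^2\le J\xi\) on \([0,R]\), and Hardy's inequality gives
\[
 \nu^2=\cE(R)+\int_0^R|v|^4\xi^{-3}\,d\xi\le\cE(R)+4J^2.\qedhere
\]
\end{proof}

\begin{theorem}[Forward profile]\label{thm:forward}
For each \(\eta>0\) there is \(p_0\) such that the following holds for \(\omega_*\ge1\) and \(p_*\ge p_0\). If \((\omega,\epsilon,\delta)\) is sufficiently close to \((\omega_*,0,0)\) and \(p_*/2\le|p|\le2p_*\), then there is a forward profile of amplitude \(p\) of the form \(Q_+=e^{i\vartheta}\nu\widetilde W(\nu\,\cdot)\), with \(\vartheta\in\RR\) and
\begin{equation}\label{eq:close}
 \|\widetilde W-W\|_\infty+(1+\omega)\nu^{-2}<\eta.
\end{equation}
\end{theorem}

\begin{proof}
Write the regular solution as \(\nu\widetilde W(\nu\,\cdot)\). For \(\epsilon=\delta=0\) we have
\[
 \Delta\widetilde W+|\widetilde W|^2\widetilde W=i\nu^{-2}(1+i\omega+r\partial_r)\widetilde W,\qquad\widetilde W(0)=1,
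\]
and \(|\widetilde W(r)|^4\le2r^{-2}\) by~\eqref{eq:energy}. So \(\widetilde W\to W\) uniformly as \((1+\omega)\nu^{-2}\to0\). For \(\nu\ge\nu_0=\sqrt{\omega_*}\,p_*/4\) we have \((1+\omega_*)\nu^{-2}\le32/p_0^2\). Thus, for large \(p_0\), \eqref{eq:close} holds at \((\omega_*,0,0)\) for all \(\nu\ge\nu_0\). By Lemma~\ref{lem:proper}, \(|p_+(\nu_0)|<p_*/2\), and \(|p_+(\nu_1)|>2p_*\) for some \(\nu_1>\nu_0\).

By Lemmas~\ref{lem:infinity} and~\ref{lem:limits}, for \(\nu\in[\nu_0,\nu_1]\) and \((\omega,\epsilon,\delta)\) near \((\omega_*,0,0)\), the regular solutions are global and \(a=p_++O(1/\xi)\) uniformly. So \(p_+\) and \(\widetilde W\in C_0\) depend continuously on all four parameters, and the strict inequalities above persist. The intermediate value theorem gives \(\nu\) with \(|p_+|=|p|\). A phase rotation then matches the amplitudes.
\end{proof}

\begin{theorem}[Unstable pair]\label{thm:pair}
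For each \(\ell_0\) there is \(\epsilon_0>0\) such that, for \(0<\epsilon<\epsilon_0\) and \(0\le\delta<\epsilon_0\), there is an unstable pair with an unstable eigenfunction in \(\cH_\ell\) for some \(\ell\ge\ell_0\).
\end{theorem}

\begin{proof}
Fix \(\ell\ge\ell_0\) and an eigenvalue \(\lambda_0>0\) from Proposition~\ref{prop:LE}. We claim that \(L_+\) has an unstable eigenvalue on \(\cH_\ell\) whenever~\eqref{eq:close} holds and \(\eta,\epsilon,\delta\) are small enough.

After a scaling and a phase rotation, \(\nu^{-2}L_+\) becomes \(L_0+K|\widetilde W|\), where
\[
 L_0=A+\nu^{-2}(1+i\omega+x\cdot\nabla),\qquad K\phi=(i-\delta)\big(2|\widetilde W|\phi+\widetilde W^2|\widetilde W|^{-1}\bar\phi\big),
\]
and \(K=0\) where \(\widetilde W=0\). By~\eqref{eq:S},
\[
 e^{sL_0}\phi=e^{(1+i\omega)s/\nu^2}(e^{\tau A}\phi)(e^{s/\nu^2}\,\cdot),\qquad\tau=\tfrac12\nu^2(e^{2s/\nu^2}-1).
\]
These operators are contractions on \(L^2\). For \(\real\lambda>0\) put
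\[
 T(\lambda)=|\widetilde W|(\lambda-L_0)^{-1}K=\int_0^\infty e^{-\lambda s}|\widetilde W|e^{sL_0}K\,ds.
\]
For fixed \(s>0\), the kernel of \(e^{sL_0}\) is bounded, and it converges locally uniformly to that of \(e^{is\Delta}\) as \(\eta,\epsilon,\delta\to0\). The multipliers on either side vanish at infinity and converge uniformly. Cutting them off to a large ball, we see that the integrand is compact and converges in norm. So \(T(\lambda)\) is compact and converges in norm, locally uniformly in \(\lambda\), to the corresponding operator \(T_W(\lambda)\) for \(L_W\).

Restrict to \(\cH_\ell\). Then \(\lambda\) is an eigenvalue exactly when \(1-T(\lambda)\) is not invertible. Since \(T_W\to0\) as \(\real\lambda\to\infty\), the analytic Fredholm theorem shows that \(1-T_W\) is invertible on a small circle about \(\lambda_0\). Suppose \(1-T\) were invertible inside this circle along a sequence \(\eta,\epsilon,\delta\to0\). The maximum principle would bound \((1-T(\lambda_0))^{-1}\) uniformly, and \(1-T_W(\lambda_0)\) would be invertible. This contradiction proves the claim.

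Now fix \(\eta\) as in the claim and \(p_0\) as in Theorem~\ref{thm:forward}. Choose a zero from Proposition~\ref{prop:large} with \(p_*\ge p_0\). For all small \(\epsilon\) and \(\delta\), Theorem~\ref{thm:backward} provides \(Q_-\), and Theorem~\ref{thm:forward} provides \(Q_+\) with the same frequency and amplitude.
\end{proof}

\section{Instability of the limiting forward solution}\label{sec:LE}

Here we prove Proposition~\ref{prop:LE}. Far from the origin, \(W\) resembles a one-dimensional periodic wave, and we exploit its transverse instability; compare~\cite{Miz}. The comparison of \(-\Delta-W^2\) with \(-\Delta-3W^2\) goes back to Jones~\cite{Jon} and Grillakis~\cite{Gri}.

Let \(v=rW\), so that \(v''+r^{-2}v^3=0\). The function \(\cE=v'^2+v^4/(2r^2)\) decreases from \(1\). Hence \(W\) is global and \(W^4\le2r^{-2}\).

\begin{lemma}\label{lem:interval}
For arbitrarily large \(\ell\) there is a compact interval \(I\subset(0,\infty)\) on which the Dirichlet problem
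\[
 -g''+\ell(\ell+1)r^{-2}g=cW^2g
\]
has three eigenvalues \(c_1,c_2,c_3\in(1,3)\).
\end{lemma}

\begin{proof}
The function \(v\) has critical points \(r_n\to\infty\). Otherwise it would eventually have one sign, say positive, and so be concave and increasing. Then \(v'\ge\int_r^\infty v^3s^{-2}\,ds\ge v^3/r\), which forces blowup at a finite \(r\).

Let \(A_n=v(r_n)\). The identity \((r\cE-vv')'=v^4/(2r^2)\) shows that \(A_n^4/r_n\) is bounded below, so \(|A_n|\to\infty\). Consequently \(A_n^{-1}v(r_n+sr_n/|A_n|)\) converges in \(C^1_{\rm loc}\) to the periodic solution of \(w''+w^3=0\) with \(2w'^2+w^4=1\). Between consecutive zeros of \(w\) we have \(\int w'^2=\int w^4\). So the mean of \(w^4\) there is \(\frac13\), and the mean of \(w^2\) is at most \(3^{-1/2}<\frac23\).

Let \(I=I_1\cup I_2\cup I_3\) consist of the nodal interval of \(v\) containing \(r_n\) and its two neighbors. Let \(\ell\) be minimal with \(\ell(\ell+1)\ge\max_Iv^2\). Then \(c_1>1\). Since \(\ell(\ell+1)/A_n^2\to1\), for large \(n\) and \(j=1,2,3\) we have
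\[
 \int_{I_j}\Big(v'^2+\frac{\ell(\ell+1)}{r^2}v^2-3W^2v^2\Big)dr=\int_{I_j}\frac{\ell(\ell+1)v^2-2v^4}{r^2}\,dr<0.
\]
The min--max principle, applied to the restrictions of \(v\) to the \(I_j\), gives \(c_3<3\).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LE}]
Let \(g_1,g_2,g_3\) be the eigenfunctions from Lemma~\ref{lem:interval}, orthonormal in \(L^2(I,W^2dr)\). Choose a non-zero real combination \(g=\sum t_jg_j\) whose derivative vanishes at both ends of \(I\), and extend all these functions by zero. Let \(Y\) be a normalized real spherical harmonic of degree \(\ell\). Then \(f=gY/r\) belongs to \(H^2\cap\cH_\ell\). With \(H=-\Delta-W^2\) we have
\[
 Hf=W\varphi,\qquad\varphi=W\sum t_j(c_j-1)g_jY/r,
\]
and
\begin{equation}\label{eq:test}
 \|\varphi\|_2^2=\sum t_j^2(c_j-1)^2<2\sum t_j^2(c_j-1)=2\langle Hf,f\rangle.
\end{equation}

For \(\lambda>0\) consider \(T_\lambda=2WH(H^2+\lambda^2)^{-1}W\) on the real-valued functions in \(\cH_\ell\). It is self-adjoint, compact and norm-continuous in \(\lambda\), and it tends to zero as \(\lambda\to\infty\). By the spectral theorem,
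\[
 \langle T_\lambda\varphi,\varphi\rangle=2\langle H^3(H^2+\lambda^2)^{-1}f,f\rangle\to2\langle Hf,f\rangle\qquad\text{as }\lambda\to0.
\]
By~\eqref{eq:test}, the largest eigenvalue of \(T_\lambda\) exceeds \(1\) for small \(\lambda\). So \(T_\lambda\psi=\psi\) for some \(\lambda>0\) and \(\psi\ne0\). Put
\[
 \phi_1=2H(H^2+\lambda^2)^{-1}W\psi,\qquad\phi_2=2\lambda(H^2+\lambda^2)^{-1}W\psi.
\]
Then \(W\phi_1=\psi\), \(\lambda\phi_1=H\phi_2\) and \(\lambda\phi_2=-(H-2W^2)\phi_1\). This says that \(\phi=\phi_1+i\phi_2\) is non-zero and \(L_W\phi=\lambda\phi\).
\end{proof}

\section{Backward solutions with large frequency}\label{sec:large}

It remains to prove Proposition~\ref{prop:large}. Let \(h=1/\omega\) and \(\xi=\sqrt\omega\,y\), where \(\omega\) may now be complex. The substitution
\begin{equation}\label{eq:madelung}
 v,\tilde v=\omega y\rho\exp\Big(\pm i\omega\int_0^y\big(w(s)-\tfrac s2\big)\,ds\Big)
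\end{equation}
turns~\eqref{eq:complex} into
\begin{equation}\label{eq:rho}
 h^2\frac{(y\rho)''}{y\rho}=w^2+1-\frac{y^2}4-\rho^2,\qquad w=\frac m{2y^2\rho^2},\qquad m'=y^2\rho^2.
\end{equation}
Regular solutions with \(\mu\ne0\) correspond to even holomorphic \(\rho\) with \(m(0)=0\) and \(\mu=\sqrt\omega\,\rho(0)\). In particular, such a solution is determined by \(\rho(0)\).

We will construct two regular solutions. One is non-oscillatory along a line close to the real axis, and the other along a line close to the imaginary axis. Their values at zero will be called \(f(\omega)\) and \(g(\omega)\). Real values of \(f\) give zeros of \(B\), and a comparison with \(g\) shows that \(\imag f\) changes sign.

\subsection{The limiting solution}

For \(h=0\), write \(w_0=yk\). Then \(\rho_0^2=1+y^2(k^2-\frac14)\), \(m_0=2y^3\rho_0^2k\), and~\eqref{eq:rho} reduces to
\begin{equation}\label{eq:k}
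 yk'=\frac{\frac12-3k+y^2(\frac14-k^2)(5k-\frac12)}{1+y^2(3k^2-\frac14)}.
\end{equation}
This is a Briot--Bouquet equation with exponent \(-3\). It has a unique holomorphic solution near zero with \(k(0)=\frac16\). The solution is even, and \(k=\frac16+\frac2{135}y^2+\cdots\). Define
\[
 \Omega^2=2\rho_0^2+4w_0^2,\qquad\beta=\frac{4w_0^2}{\Omega^2},\qquad\zeta=\int_0^y\Omega.
\]
The denominator in~\eqref{eq:k} is \(\Omega^2/2\). A dot denotes \(d/d\zeta\), and \([S]_r\) denotes the open \(r\)-neighborhood of a set \(S\).

\begin{lemma}\label{lem:slow}
Let \(S\) be the union of the four sectors of half-angle \(2\alpha\) about the real and imaginary half-axes. For small \(\alpha,r>0\), \(y\) is an odd holomorphic function of \(\zeta\in[S]_{2r}\), vanishing only at zero. The functions \(k,\rho_0,\Omega\) are even, holomorphic and non-zero there, and positive on both axes. On the imaginary axis \(k\le\frac16\). As \(\zeta\to\infty\) we have \(|y|\asymp|\Omega|\asymp|\zeta|^{1/2}\) and, for some \(\kappa>0\),
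\begin{align*}
 y^2\rho_0^2&=\kappa+O(|\zeta|^{-1}),& m_0&\sim\kappa y,&\beta&=1+O(|\zeta|^{-2})&&\text{near the real axis},\\
 |\rho_0|&\asymp|y|,&\zeta\dot m_0/m_0&\to\tfrac52,&\beta&\to-\tfrac1{11}&&\text{near the imaginary axis}.
\end{align*}
\end{lemma}

\begin{proof}
For \(y>0\), the conditions \(0<k<\frac12\) and \(\rho_0^2>0\) persist. Indeed, \(k'<0\) at \(k=\frac12\), and the increase of \(m_0\) keeps \(k\) and \(\rho_0^2\le1\) away from zero on bounded intervals. So the solution is global, and \(\rho_0^2>0\) forces \(k=\frac12+O(y^{-2})\).

For imaginary \(y\ne0\) and \(\frac1{10}\le k\le\frac16\), the denominator in~\eqref{eq:k} is at least \(1+|y|^2/6\). The right-hand side is negative at \(k=\frac16\) and positive at \(k=\frac1{10}\). So \(k\) stays between these values. For large \(|y|\) we have \(yk'\le-c(k-\frac1{10})+C|y|^{-2}\), and hence \(k\to\frac1{10}\).

Near either limit \(k_\infty\), the right-hand side of~\eqref{eq:k} is \(O(|k-k_\infty|+|y|^{-2})\) for large complex \(y\). Integrating along circular arcs extends \(k\), with the same asymptotics, to the far parts of sectors about the axes. Now use \(ym_0'/m_0=1/(2k)\). Near the real axis it gives \(m_0=\kappa y(1+O(y^{-2}))\), and hence the claims on \(\rho_0\) and \(\beta\). Near the imaginary axis we get \(\rho_0^2\sim-\frac6{25}y^2\), \(\Omega^2\sim-\frac{11}{25}y^2\) and \(ym_0'/m_0\to5\).

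Finally, \(\zeta\) maps each axis diffeomorphically onto itself, and \(d\log\zeta/d\log y\to2\) in the sectors. So it has a holomorphic inverse on \([S]_{2r}\) when \(\alpha\) and \(r\) are small.
\end{proof}

\subsection{Existence of a fixed point}

We use five domains in the \(\zeta\)-plane:
\begin{gather*}
 D_1=[e^{i\alpha}\RR]_r,\qquad D_2=[ie^{-i\alpha}\RR]_r,\qquad D_3=\Big[\bigcup_{|\varphi|\le\alpha}ie^{i\varphi}\RR\Big]_r,\\
 D_4=\Big[\frac r2+\bigcup_{\varphi=\pm\alpha}e^{i\varphi}\RR_+\Big]_{r/4},\qquad D_5=\Big[\frac r2+\bigcup_{|\varphi|\le\alpha}e^{i\varphi}\RR_+\Big]_{r/4}.
\end{gather*}
Each is star-shaped about a base point \(\zeta_1\), which is \(0\) for the first three and \(r/2\) for the last two. On the first three we consider only even functions. We call \(\omega\) \emph{admissible} for \(D_1\) and \(D_2\) if \(-\frac\alpha2<\arg\omega<\frac\pi2+\frac\alpha2\), and for the other domains if \(\omega>0\). For admissible \(\omega\), each point of the domain lies on a path in the domain, made of two half-lines, along which
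\begin{equation}\label{eq:path}
 \imag(\omega\,d\zeta)\ge c|\omega||d\zeta|.
\end{equation}
These are the progressive paths of Liouville--Green theory~\cite{Olv}.

On each domain, let \(Y\) be the space of holomorphic functions with finite norm \(\|\phi\|_Y=\sup\langle\zeta\rangle^{1/4}|\phi|\), and put
\[
 \|\phi\|_h=\|\phi\|_Y+|h|\|\dot\phi\|_Y.
\]
On \(D_2\) and \(D_3\) let \(X=Y\). On \(D_1\), \(D_4\) and \(D_5\), let \(X\) consist of the bounded holomorphic functions that equal a constant plus \(O(|\zeta|^{-1/4})\) on each end of the domain, with the natural norm. In all cases \(X\) is closed under multiplication and \(Y\) is an ideal in it. Let
\[
 \cA\psi(\zeta)=\frac1{m_0(\zeta)}\int_{\zeta_1}^\zeta\psi\,dm_0.
\]
Integrating along segments and using Lemma~\ref{lem:slow}, we see that \(\cA-1\colon X\to Y\) is bounded.

Look for \(\rho=\rho_0(1+\psi)\) with \(m(\zeta_1)=m_0(\zeta_1)+\sigma\), where \(\sigma=0\) if \(\zeta_1=0\). Put \(j=y\rho_0\Omega^{1/2}\), \(\mathcal D\psi=\ddot\psi+2(\dot j/j)\dot\psi\) and \(\Psi=2\psi+\psi^2\). Then~\eqref{eq:rho} becomes
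\begin{equation}\label{eq:psi}
 h^2\mathcal D\psi=\frac{1+\psi}{\Omega^2}\Big(w^2-w_0^2-\rho_0^2\Psi-h^2\frac{(y\rho_0)''}{y\rho_0}\Big),\qquad\frac w{w_0}=1+\frac{\sigma/m_0+(\cA-1)\Psi}{1+\Psi}.
\end{equation}
The right-hand side of the first equation is a holomorphic function of small \((\psi,\sigma,h^2)\), with \(\psi\in X\) and values in \(Y\). It vanishes at the origin, where its derivative in \(\psi\) is \(\beta\cA-1\).

Some coefficients below have a pole at \(\zeta=0\), but the functions to be estimated are holomorphic. By the maximum principle it suffices to estimate them outside a fixed small disk. There Cauchy's estimates show that \(\dot j/j\), \(\dot m_0/m_0\) and \(\dot\beta\) are \(O(|\zeta|^{-1})\), and that their derivatives are \(O(|\zeta|^{-2})\).

\begin{lemma}\label{lem:linear}
The following hold on each of the five domains.
\begin{enumerate}
\item The map \(1-\beta\cA\colon X\to Y\) is an isomorphism. If \(\phi=(1-\beta\cA)\psi\), then \(\|\mathcal D(\psi-\phi)\|_Y\le C(\|\phi\|_Y+\|\dot\phi\|_Y)\).
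\item For admissible \(|\omega|\ge1\) and \(q\in Y\), the equation \(h^2j^{-1}\partial_\zeta^2(j\phi)+\phi=q\) has a unique solution in \(Y\), and \(\|\phi\|_h\le C\|q\|_Y\).
\end{enumerate}
\end{lemma}

\begin{proof}
On bounded parts of the domain, \(\psi=\phi+\beta\cA\psi\) is a Volterra equation along segments from \(\zeta_1\). Its kernel is bounded, since \(\beta=O(\zeta^2)\) at zero. So it has a unique holomorphic solution. The function \(\chi=\cA\psi\) satisfies
\[
 \dot\chi=\frac{\dot m_0}{m_0}\big(\phi+(\beta-1)\chi\big).
\]
We integrate this along the same segments. Near the real axis the coefficient of \(\chi\) is \(O(|\zeta|^{-3})\). So \(\chi\) is bounded and \(|\dot\chi|\le C|\zeta|^{-5/4}\|\phi\|_Y\). Near the imaginary axis the coefficient is \((-\frac{30}{11}+o(1))/\zeta\). Since \(\frac{30}{11}>\frac14\), we get \(\|\chi\|_Y\le C\|\phi\|_Y\). In both cases \(\psi=\phi+\beta\chi\) is bounded in \(X\) by \(C\|\phi\|_Y\). The bound for \(\mathcal D(\beta\chi)\) follows from the equation for \(\dot\chi\) and its derivative.

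For the second part, take a path through \(\zeta\) as in~\eqref{eq:path}, running from \(\infty_-\) to \(\infty_+\), and set
\[
 j\phi=\frac\omega{2i}\Big(\int_{\infty_-}^\zeta e^{i\omega(\zeta-s)}(jq)(s)\,ds+\int_\zeta^{\infty_+}e^{i\omega(s-\zeta)}(jq)(s)\,ds\Big).
\]
By Cauchy's theorem this does not depend on the path, and it defines a holomorphic solution. At arclength \(l\) from \(\zeta\), the exponentials are at most \(e^{-c|\omega|l}\). Also, \(|j|\) is comparable to a power of \(|\zeta|\) at infinity. This gives the bounds for \(\phi\) and \(h\dot\phi\). No non-zero combination of \(e^{\pm i\omega\zeta}\) is polynomially bounded on the path, which gives uniqueness. On the first three domains it also shows that \(j\phi\) is odd, so \(\phi\) is even and holomorphic at zero.
\end{proof}

\begin{proposition}\label{prop:fixed}
There is \(\eta_0>0\) such that, on each domain, for all large admissible \(\omega\) and small \(\sigma\), equation~\eqref{eq:psi} has exactly one solution \(\psi\in X\) with \(\|(1-\beta\cA)\psi\|_h\le\eta_0\). This norm is in fact \(O(|h|^2+|\sigma|)\). On \(D_1\) and \(D_2\) the solution is holomorphic in \(\omega\). The same holds on the narrower strip \([e^{i\alpha}\RR]_{r/2}\).
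\end{proposition}

\begin{proof}
In terms of \(\phi=(1-\beta\cA)\psi\), the equation is
\[
 h^2j^{-1}\partial_\zeta^2(j\phi)+\phi=h^2(\ddot j/j)\phi-h^2\mathcal D(\psi-\phi)+\mathcal N(\phi,\sigma,h^2).
\]
Here \(\mathcal N\) is holomorphic with values in \(Y\), and both \(\mathcal N\) and \(D_\phi\mathcal N\) vanish at the origin. Invert the left-hand side by Lemma~\ref{lem:linear}. On the ball \(\|\phi\|_h\le\eta_0\), the resulting map has Lipschitz constant \(O(|h|+|\sigma|+\eta_0)\), and its value at zero is \(O(|h|^2+|\sigma|)\). So it is a contraction. Its iterates are holomorphic in \(\omega\) and converge uniformly.
\end{proof}

Let \(f(\omega)\) and \(g(\omega)\) be the values \(\rho(0)\) of the solutions on \(D_1\) and \(D_2\), respectively. Both are \(1+O(|h|^2)\). For \(\omega>0\), uniqueness shows that the solution on \(D_3\) satisfies \(\psi(\bar\zeta)=\overline{\psi(\zeta)}\), and that it extends the solution on \(D_2\). Being even, it is real on the imaginary axis. In particular, \(g(\omega)\) is real for \(\omega>0\).

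\subsection{Return to the real axis}

\begin{lemma}\label{lem:real}
Let \(\omega_*>0\) be large, suppose that \(f(\omega_*)\) is real, and put \(\mu_*=\sqrt{\omega_*}f(\omega_*)\).
\begin{enumerate}
\item We have \(B(\mu_*,\omega_*)=0\) and \(|p(\mu_*,\omega_*)|^2=\kappa\omega_*^2(1+O(\omega_*^{-2}))\).
\item If \((\mu,\omega)\in\CC\times\RR\) is close to \((\mu_*,\omega_*)\) and \(B(\mu,\omega)=0\), then \(\mu=\sqrt\omega f(\omega)\).
\end{enumerate}
\end{lemma}

\begin{proof}
Let \(\psi_*\) be the solution on \(D_1\). Its reflection \(\overline{\psi_*(\bar\zeta)}\) is a regular solution with the same value at zero. So the two fit together to a solution on the union of \(D_1\) and its mirror image, which contains \(D_4\). On \(D_4\) this solution has \(\sigma=O(h^2)\). It also has \(\|(1-\beta\cA)\psi_*\|_h=O(h^2)\), because the change of base point only adds \(\beta m_0^{-1}\int_0^{r/2}\psi_*\,dm_0\). By uniqueness on \(D_4\), it is the restriction of the solution on \(D_5\) with the same \(\sigma\).

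Thus \(\psi_*\) extends to the simply connected set \(D_1\cup D_5\), which contains the closed sector \(0\le\arg\zeta\le\alpha\). On the real axis,
\[
 |v|^2=\omega_*^2y^2\rho_0^2(1+\psi_*)^2.
\]
This gives the formula for \(|p|^2\). The right-hand side is bounded and holomorphic in a sector about the real axis, so its derivative tends to zero. But \((|v|^2)'=2\real(\bar ab)=2\real(\bar pBE)+o(1)\), and \(E\) winds around the unit circle infinitely often. Hence \(B=0\).

For the second part, note that when \(B=0\) the vector \(Z=(z,\tilde z,b,\tilde b)\) satisfies, for large real \(\xi\),
\[
 Z(\xi)=\Big(p,\tilde p,0,\frac{\tilde B}{E(\xi)}\Big)-\int_\xi^\infty\operatorname{diag}\Big(1,1,\frac{E(\xi)}{E(s)},\frac{E(s)}{E(\xi)}\Big)\mathcal G\big(Z(s),s^{-1}\big)\frac{ds}{s^2}.
\]
Here \(\mathcal G\) is a polynomial, by~\eqref{eq:zb}. Consider the same equation on
\[
 \Sigma=\{\xi:\ 0\le\arg\xi<\pi/4,\ \real\xi^2\ge R^2\},
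\]
integrating along the curves \(s^2\in\xi^2+\RR_+\). Since \(E=e^{-i\xi^2/2}\xi^{2i\omega}\), the function \(1/E\) is bounded on \(\Sigma\) and the diagonal matrix is bounded along these curves. Moreover, \(\int|s|^{-2}|ds|\le C/|\xi|\). So for large \(R\) the equation is solved by contraction, uniformly for \((\mu,\omega)\) near \((\mu_*,\omega_*)\). This continues the solution holomorphically from the real axis into \(\Sigma\), with \(v\tilde v=p\tilde p+O(1/|\xi|)\) uniformly.

The far right part of \(D_1\) corresponds to a subset of \(\Sigma\). There \((1+\psi)^2=v\tilde v/(\omega y\rho_0)^2\) equals \(p\tilde p/(\kappa\omega^2)+O(|\zeta|^{-1/2})\), uniformly. On compact subsets of \(D_1\cup D_5\), the solution converges to the one at \((\mu_*,\omega_*)\) by continuous dependence. These two continuations agree, since both are obtained from the real axis through the sector \(0\le\arg\zeta\le\alpha\). Using evenness, we conclude that \(\psi\to\psi_*\) in \(X\) on \([e^{i\alpha}\RR]_{3r/4}\) as \((\mu,\omega)\to(\mu_*,\omega_*)\) through zeros of \(B\). By Cauchy's estimate, \(\psi\) then lies in the uniqueness class of Proposition~\ref{prop:fixed} on \([e^{i\alpha}\RR]_{r/2}\). Hence \(\rho(0)=f(\omega)\).
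\end{proof}

\subsection{Continuation to zero frequency}

We must exclude the possibility that \(f=g\), in which case the zeros of \(B\) would form a curve. We do so by following the solution on the imaginary axis down to \(\omega=0\), where Lemma~\ref{lem:zero} applies.

\begin{lemma}\label{lem:continuation}
The function \(\sqrt\omega\,g(\omega)\), defined for large \(\omega>0\), extends to a positive real-analytic function on \((0,\infty)\) with a positive limit at zero.
\end{lemma}

\begin{proof}
For the solution on \(D_3\), regard \(P(\eta)=\sqrt\omega\,\rho(i\eta/\sqrt\omega)\) as a radial function on \(\RR^3\). By~\eqref{eq:rho},
\begin{equation}\label{eq:P}
 \Delta P=(P^2-V)P,\qquad V=\omega+\eta^2\big(\tfrac14-k_P^2\big),\qquad k_P(\eta)=\frac12\int_0^1t^2\frac{P(t\eta)^2}{P(\eta)^2}\,dt.
\end{equation}
Call a positive radial solution with \(\omega>0\) \emph{good} if \(\log(P/\langle\eta\rangle)\) is bounded and \(k_P\le\frac15\). For large \(\omega\) our solution is good, since \(k_P=w/y\le\frac16+O(h^2)\). Also, \(\log(P/\langle\eta\rangle)\) depends continuously on \(\omega\) in the supremum norm.

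\emph{Step 1: a maximum principle.} Let \(P\) be good and put \(\Delta_P\psi=P^{-2}\operatorname{div}(P^2\nabla\psi)\). If \(\psi\) is radial and bounded, and \(\Delta_P\psi\ge c>0\) wherever \(\psi>M\), then \(\psi\le M\). Indeed, \(\psi\) has no local maximum above \(M\), so once it exceeds \(M\) it is non-decreasing. Integrating \((\eta^2P^2\psi')'\ge c\eta^2P^2\) then makes \(\psi\) unbounded.

\emph{Step 2: a priori bounds.} The function \(P_-=(\omega+\frac{21}{100}\eta^2)^{1/2}\) is subharmonic, and \(V\ge P_-^2\). So \(\psi=P_-/P\) satisfies \(\Delta_P\psi\ge P^2\psi(\psi^2-1)\). Step 1 gives \(P\ge P_-\).

If the maximum of \(P\) over the ball of radius \(\eta\) is attained at a radius \(s<\eta\), then
\[
 P(s)^2\le V(s)\le\omega+\tfrac14\eta^2\le\tfrac{25}{21}P(\eta)^2.
\]
Hence \(P(s)^2\le\frac{25}{21}P(\eta)^2\) for all \(s\le\eta\). It follows that \(k_P\le\frac{25}{126}<\frac15\).

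Also \(P(0)\ge\frac15\). Otherwise \(\Delta P\le P^3\) would give \(P\le2P(0)<\frac25\) on \([0,1]\), whereas \(P(1)^2\ge\frac{21}{100}\). So \(P\) is bounded below by an absolute constant.

\emph{Step 3: continuation.} The function \(\tilde P=P(1+\psi)\) solves~\eqref{eq:P} with parameter \(\tilde\omega\) if and only if
\[
 P^{-2}\Delta_P\psi=(1+\psi)\Big(2\psi+\psi^2+\frac{\omega-\tilde\omega+\eta^2(k_{\tilde P}^2-k_P^2)}{P^2}\Big).
\]
The right-hand side is analytic in \((\psi,\tilde\omega)\) near \((0,\omega)\), in the space of bounded continuous radial functions. Its derivative in \(\psi\) there is \(2+T\), where \(T\psi\) is \(4\eta^2k_P^2P^{-2}\) times the difference between an average of \(\psi\) and \(\psi\) itself. Thus
\[
 \|T\|\le8\cdot\tfrac1{25}\cdot\tfrac{100}{21}=\tfrac{32}{21}<2.
\]
The operator \(2-P^{-2}\Delta_P\) has an inverse of norm at most \(\frac12\). Existence follows from the Dirichlet problems on large balls, and uniqueness from Step 1. The implicit function theorem now gives a locally unique analytic branch through \(P\). It consists of good solutions by Step 2, and
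\[
 \|\partial_\omega\log P\|_\infty\le\tfrac{21}{10}\|P^{-2}\|_\infty\le C.
\]
So \(\log(P/\langle\eta\rangle)\) converges uniformly at any finite endpoint of the branch, and the limit is good if the endpoint is positive. Hence the branch continues to all \(\omega>0\), and \(P(0)\) has a positive limit as \(\omega\downarrow0\).
\end{proof}

\subsection{Sign changes}

The next estimate uses the iteration of Cauchy estimates familiar from averaging theory~\cite{Nei}.

\begin{lemma}\label{lem:exp}
For large \(|\omega|\) with \(0\le\arg\omega\le\frac\pi2\) we have \(|f(\omega)-g(\omega)|\le Ce^{-c|\omega|}\).
\end{lemma}

\begin{proof}
On a small fixed disk \(|y|\le r_1\), both solutions are holomorphic and close to \(1\). They satisfy
\[
 h^2\Big(\rho''+\frac2y\rho'\Big)=\rho-\rho^3+\frac{y^2}4\Big(\rho^{-3}\Big(\int_0^1t^2\rho(ty)^2\,dt\Big)^2-\rho\Big).
\]
Let \(d\) be their difference and let \(\|\cdot\|_s\) be the supremum over \(|y|\le s\). The derivative of \(\rho-\rho^3\) at \(1\) is \(-2\), and the last term has Lipschitz constant \(O(r_1^2)\) in each of these norms. So for small \(r_1\) and \(s+4|h|\le r_1\), using \(d'(0)=0\) and Cauchy's estimate,
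\[
 \|d\|_s\le|h|^2\Big\|d''+\frac2yd'\Big\|_s\le3|h|^2\|d''\|_s\le\frac38\|d\|_{s+4|h|}.
\]
Iterating from \(s=0\) proves the lemma.
\end{proof}

We recall Landau's theorem~\cite[Chapter~II, Theorem~5b]{Wid}: if the Laplace transform of a non-negative function has a finite abscissa of convergence, then it is singular at the real point of that abscissa. Its use to force sign changes is borrowed from analytic number theory.

\begin{lemma}\label{lem:sign}
For every large \(\omega_1\), the function \(\imag f\) takes both signs on \([\omega_1,\infty)\).
\end{lemma}

\begin{proof}
Suppose not. Let \(\Phi(t)=(f-g)(\omega_1+t)\). Since \(g\) is real on the real axis, \(\imag\Phi\) has one sign for \(t\ge0\). By Lemma~\ref{lem:exp}, \(|\Phi(t)|\le Ce^{-c|t|}\) in the closed first quadrant. For \(|\lambda|<c\) we may rotate the contour:
\[
 I(\lambda):=\int_0^\infty\Phi(t)e^{\lambda t}\,dt=i\int_0^\infty\Phi(it)e^{i\lambda t}\,dt.
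\]
The last integral is holomorphic for \(|\imag\lambda|<c\) and bounded for real \(\lambda\). The same is therefore true of the continuation of
\[
 \int_0^\infty\imag\Phi(t)\,e^{\lambda t}\,dt=\frac1{2i}\Big(I(\lambda)-\overline{I(\bar\lambda)}\Big).
\]
By Landau's theorem this integral converges for all real \(\lambda\), and so it is bounded as \(\lambda\to+\infty\). Monotone convergence gives \(\imag\Phi=0\) on \([0,\infty)\).

By reflection, \(\Phi\) extends to the right half-plane, with \(|\Phi(t)|\le Ce^{-c|t|}\). A non-zero bounded holomorphic function there has \(\int\log|\Phi(it)|\,(1+t^2)^{-1}dt>-\infty\). Hence \(\Phi=0\), and \(f=g\) is real on \([\omega_1,\infty)\). Lemma~\ref{lem:real} then gives \(B(\sqrt\omega\,g(\omega),\omega)=0\) for all large \(\omega\). By Lemma~\ref{lem:continuation} and the analyticity of \(B\), this identity continues to all \(\omega>0\). Letting \(\omega\downarrow0\) contradicts Lemma~\ref{lem:zero}.
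\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
Put \(\mu(\omega)=\sqrt\omega f(\omega)\). By Lemma~\ref{lem:sign}, the real-analytic function \(\imag\mu(\omega)\) has arbitrarily large isolated zeros \(\omega_*\) at which it changes sign. Let \(\mu_*=\mu(\omega_*)\). By Lemma~\ref{lem:real}, \(B(\mu_*,\omega_*)=0\) and \(|p(\mu_*,\omega_*)|\sim\sqrt\kappa\,\omega_*\).

By the same lemma, for real \(\omega\) near \(\omega_*\), the holomorphic function \(B(\cdot,\omega)\) has no zero near \(\mu_*\) other than \(\mu(\omega)\). Let \(n\ge1\) be the order of the zero of \(B(\cdot,\omega_*)\) at \(\mu_*\). Rouché's theorem gives
\[
 B(\mu,\omega)=(\mu-\mu(\omega))^nB_1(\mu,\omega),
\]
with \(B_1\) continuous and non-zero near \((\mu_*,\omega_*)\).

Consider the real rectangle \(|\mu-\mu_*|\le\eta\), \(|\omega-\omega_*|\le\eta'\), with \(\eta'\ll\eta\ll1\). The real part of \(\mu-\mu(\omega)\) has opposite signs on the sides \(\mu=\mu_*\pm\eta\), and its imaginary part has opposite signs on the other two sides. So its winding number along the boundary is \(\pm1\), and that of \(B\) is \(\pm n\ne0\).
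\end{proof}

\end{document}
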